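\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\gen}[1]{\langle{#1}\rangle}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\bias}{bias}
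\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Z}{Z}
\DeclareMathOperator{\Ent}{\mathbf{H}}
\DeclareMathOperator{\Def}{\mathbf{D}}

\title{Polynomial inverse theorem for the $U^d$ norm in high characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Polynomial Gowers Inverse conjecture over $\F_p$ for every $d\le p$: a $1$-bounded function on $\F_p^n$ with $U^d$ norm $\delta$ has correlation at least $\delta^{O_{d,p}(1)}$ with a polynomial phase of degree below $d$. This was known for $d\le 4$, and the best bound for larger $d$ was quasi-polynomial. For phases of polynomials of any bounded degree below the characteristic, we also obtain an exponent that is independent of the field.

The main step is a polynomial structure theorem for Freiman multihomomorphisms, valid in every characteristic. Its proof alternates two operations on approximate homomorphisms with values in multilinear forms. One lowers the partition rank of the errors at the expense of density, and the other recovers the density by decoding a direct product.
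\end{abstract}

\section{Introduction}

Fix a prime $p$ and put $e(y)=e^{2\pi iy/p}$. For $g\colon\F_p^n\to\CC$, let $\D^*_vg(x)=g(x+v)\overline{g(x)}$. The \emph{Gowers norm} and the \emph{weak Gowers norm} of $g$ are given by
\[\norm{g}_{U^d}^{2^d}=\Exp_{x,v_1,\ldots,v_d}\D^*_{v_1}\cdots\D^*_{v_d}g(x)
\quad\text{ and }\quad
\norm{g}_{u^d}=\max_{\deg(P)<d}\big|\Exp_x g(x)e(-P(x))\big|.\]
The first measures how much $g$ resembles a polynomial phase locally, and the second measures this globally. The Cauchy--Schwarz inequality gives $\norm{g}_{u^d}\le\norm{g}_{U^d}$. The inverse theorem of Bergelson, Tao and Ziegler~\cite{BTZ10,TZ10} is a qualitative converse: if $p\ge d$, $\norm{g}_\infty\le1$ and $\norm{g}_{U^d}\ge\delta>0$, then $\norm{g}_{u^d}$ is at least a positive quantity depending only on $\delta$, $d$ and $p$. The \emph{Polynomial Gowers Inverse} conjecture asks for this quantity to be a power of $\delta$.

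For $d\le2$ the conjecture is elementary. The case $d=3$ follows from the Polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT24,GGMT25}, and the case $d=4$ was proved very recently by Green and Peluse~\cite{GP26}.\footnote{They also report a similar result for $p\ge5$ by Albinhassan, Kelbel, Mercuri and Michalewski, and remark that their own methods seem capable of reaching $d=5$.} For general $d$, Gowers and Mili\'cevi\'c~\cite{GM20} gave the first effective bound, and Mili\'cevi\'c~\cite{Mil26} improved it to the quasi-polynomial $\exp(-\log^{O(1)}(2/\delta))$.

Another line of work, begun by Green and Tao~\cite{GT09}, assumes that $g$ is itself the phase of a polynomial $f$ of bounded degree. Milo and Moshkovitz~\cite{MM26} obtained the nearly polynomial bound $\exp(-O_d(\log^{1+o(1)}(1/\delta)))$ when $\deg(f)\le d+1$, and when $f$ is homogeneous of degree below $2d$. This followed a polynomial bound of Mili\'cevi\'c and Ran{\dj}elovi\'c in degree $d$ (see~\cite{MM26}). The $o(1)$ comes from comparing partition rank with analytic rank, and it can now be removed using a theorem of Chen and Ye~\cite{CY26}.

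\subsection{Gowers inverse with no degree assumption}

Our main result is the conjecture in high characteristic, for all $d$ and all bounded functions.

\begin{main}\label{thm:PGI}
Let $1\le d\le p$. Every $g\colon\F_p^n\to\CC$ with $\norm{g}_\infty\le1$ satisfies
\[\norm{g}_{u^d}\ge\norm{g}_{U^d}^{O_{d,p}(1)}.\]
\end{main}

Let $G_1,\ldots,G_k,H$ be finite-dimensional vector spaces over $\F_p$. A \emph{line} in $G_1\times\cdots\times G_k$ is a set obtained by fixing all but one of the $k$ coordinates. A map $\phi$ from a subset $A$ of this product to $H$ is a \emph{Freiman multihomomorphism} if $\phi(a)+\phi(b)=\phi(a')+\phi(b')$ whenever $a,b,a',b'\in A$ lie on a common line and $a+b=a'+b'$. As in~\cite{GM20,Mil26}, the inverse theorem is deduced from a structure theorem for such maps. The latter needs no assumption on $p$.

\begin{main}\label{thm:multi}
A Freiman multihomomorphism on a subset of $G_1\times\cdots\times G_k$ of density $\delta$ agrees with a multiaffine map $G_1\times\cdots\times G_k\to H$ on a set of density at least $(\delta/2)^{O_{k,p}(1)}$.
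\end{main}

Along the way we show that an approximate homomorphism into $k$-linear forms, with errors of partition rank $r$, is within partition rank $O(r)$ of an affine map on a set of density $p^{-O(r)}$ (Theorem~\ref{thm:linear}). Questions of this kind were raised by Kazhdan and Ziegler~\cite{KZ18}, and the case of matrices is the main proposition of~\cite{GP26}.

The exponent in Theorem~\ref{thm:PGI} depends on $p$, as it does in the known cases $d=3,4$, whereas the bounds of~\cite{MM26} are uniform in the field. A separate, short argument gives this uniformity in every bounded degree. For a finite field $\F$ with a nontrivial additive character $\chi$, write $\bias(f)=|\Exp\chi(f)|$ and $\cor_{<d}(f)=\max_{\deg(P)<d}\bias(f-P)$. With $\D^df$ denoting the $d$-fold additive derivative, we have $\bias(\D^df)=\norm{\chi(f)}_{U^d}^{2^d}$.

\begin{main}\label{thm:degree}
Let $\F$ be any finite field and let $1\le d\le k<\ch(\F)$. Every polynomial $f\colon\F^n\to\F$ of degree at most $k$ satisfies
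\[\cor_{<d}(f)\ge\bias(\D^df)^{O_k(1)}.\]
\end{main}

We do not settle the conjecture for $p<d$, where non-classical polynomials enter~\cite{TZ12}. The assumption $p\ge d$ is used only in the passage from Theorem~\ref{thm:multi} to Theorem~\ref{thm:PGI}.

\section{Preliminaries and proof outline}

\subsection{Preliminaries}

Vector spaces are finite-dimensional, and over $\F_p$ unless stated otherwise. Logarithms are to base $p$. Implied constants depend only on $p$ and on the number of vector variables; in Sections~\ref{sec:degree} and~\ref{sec:elim} they do not depend on the field. A set is \emph{$r$-dense} if it contains at least a $p^{-r}$ fraction of its ambient vector space. Density always refers to that space, even when we speak of a subset of another set.

Given spaces $V_1,\ldots,V_k$ over $\F_q$ and $I\sub[k]$, put $V_I=\prod_{i\in I}V_i$, let $M_I$ be the space of multilinear forms on $V_I$, and put $M=M_{[k]}$. For $k\ge2$, the \emph{partition rank} $\PR(T)$ of $T\in M$ is the least number of products $\gamma(y_I)\gamma'(y_{[k]\setminus I})$ of multilinear forms, with $\emptyset\ne I\ne[k]$, that sum to $T$. The \emph{analytic rank} is $\AR(T)=-\log_q\bias(T)$. It is subadditive and at most $\PR(T)$~\cite{Lov19}. We freely identify $T$ with a multilinear map $V_{[k-1]}\to V_k^*$; then $\Exp\chi(T)$ is the probability that this map vanishes.

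\begin{theorem}[Chen--Ye~\cite{CY26}]\label{thm:CY}
Every $k$-linear form $T$ over a finite field satisfies $\PR(T)=O_k(\AR(T))$.
\end{theorem}

\begin{lemma}\label{lemma:zeros}
If a multiaffine map $V_1\times\cdots\times V_j\to H$, with $j\ge1$, vanishes on an $r$-dense set, then its $j$-linear part has partition rank $O(r)$ as a $(j+1)$-linear form.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, the map vanishes on a $2^jr$-dense set of boxes $\prod_i\{y_i,y_i'\}$. Its alternating sum over a box is its $j$-linear part evaluated at $y-y'$. That part thus has analytic rank at most $2^jr$, and Theorem~\ref{thm:CY} applies.
\end{proof}

A \emph{triple} in $G$ is a tuple $t=(x_1,x_2,x_3)\in G^3$ with $x_1+x_2+x_3=0$; the triples form a vector space. For a set $\T$ of triples, $\T_1$ is its set of first coordinates. The \emph{defect} of three maps $\phi=(\phi_1,\phi_2,\phi_3)$ on $G$ is
\[\partial\phi(t)=\phi_1(x_1)+\phi_2(x_2)+\phi_3(x_3).\]
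We use the Polynomial Freiman--Ruzsa theorem in its standard form for maps, which incorporates the Balog--Szemer\'edi--Gowers theorem.

\begin{theorem}[\cite{GGMT24,GGMT25}]\label{thm:PFR}
Let $r\ge1$ and $A\sub G$. A map $A\to H$ that respects at least $p^{-r}|G|^3$ additive quadruples in $A$ agrees with an affine map on an $O(r)$-dense subset of $A$.

In particular, if $\partial\phi=0$ on an $r$-dense set of triples $\T$, then $\phi_1$ agrees with an affine map on an $O(r)$-dense subset of $\T_1$.\footnote{By two applications of Cauchy--Schwarz, $\phi_1$ respects at least $p^{-4r}|G|^3$ additive quadruples in $\T_1$.}
\end{theorem}

\begin{definition}
Let $k\ge2$. An \emph{$(s,r)$-approximate homomorphism} consists of maps $\phi_1,\phi_2,\phi_3\colon G\to M$ and an $s$-dense set of triples $\T$ on which $\PR(\partial\phi(t))\le r$. It is \emph{$\rho$-linearizable} if some affine $L\colon G\to M$ satisfies $\PR(\phi_1(x)-L(x))\le\rho$ on a $\rho$-dense subset of $\T_1$.
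\end{definition}

Let $R_k(r)$ be the least $\rho$ such that every $(r,r)$-approximate homomorphism into $k$-linear forms is $\rho$-linearizable. Let $F_k(r)$ be the least $\rho$ such that every Freiman multihomomorphism in $k$ variables on an $r$-dense set agrees with a multiaffine map on a $\rho$-dense set. Both functions are nondecreasing. By~\cite{GM20} or~\cite[Theorem~2]{Mil26}, $F_k(r)$ is finite, and this is all we use from those papers. Theorem~\ref{thm:multi} is the first half of the following statement.

\begin{theorem}\label{thm:linear}
For $r\ge1$ we have $F_k(r)=O(r)$ for every $k\ge1$, and $R_k(r)=O(r)$ for every $k\ge2$.
\end{theorem}

\subsection{Proof outline}

We do not linearize in one go. Instead, for small $\eps$ we prove the recursion
\begin{equation}\label{eq:rec}
F_k(r)\le\eps^{-C}r+C\cdot F_k\big(C\eps\log^3(1/\eps)\,r\big)\qquad(r\ge1/\eps),
\end{equation}
where $C$ does not depend on $\eps$. A single small value of $\eps$ then gives a linear bound. Improving an object by a constant factor at linear cost is also the strategy of~\cite{GGMT25} and of~\cite{MZ26,CY26}.

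Induction on $k$ bounds $F_k$ in terms of $R_k$, so consider an $(r,r)$-approximate homomorphism. In Section~\ref{sec:rank} we change it by forms of partition rank $\eps^{-O(1)}r$ so that its defects have partition rank about $\eps r$. This step is linear algebra. We treat the factors of the defects one set of variables $I$ at a time. First we make the factors on $V_I$ depend on single points of $G$ rather than on triples, then we make them constant, and at the end we project all constant factors away. Since $O(\eps r)$ exceptional factors are allowed, $\eps^{-O(1)}$ samples from a family of subspaces suffice to capture a typical member. The projections are constructed in Section~\ref{sec:elim}, following Chen and Ye.

The price is that the set of triples is now only $\eps^{-O(1)}r$-dense. Section~\ref{sec:density} shows that this loss can almost entirely be undone. Given an $(Nr,r)$-approximate homomorphism, we evaluate its values at $N$ points simultaneously and apply Theorem~\ref{thm:PFR} once to all $N$ evaluations. This costs $O(Nr)$ in total, and so $O(r)$ per point. An entropy argument isolates one of the $N$ points at a cost of $O(r\log^2N)$, and produces a Freiman multihomomorphism on an $O(r\log^2N)$-dense set. As $N=\eps^{-O(1)}$, we arrive at~(\ref{eq:rec}).

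\section{Decomposition lemma and the bounded-degree case}\label{sec:degree}

This section proves Theorem~\ref{thm:degree}, and is not needed later. The idea is to keep expanding a phase into phases of lower degree, setting aside those that have small $U^d$ norm.

\begin{lemma}[decomposition lemma]\label{lemma:decomp}
Let $d\ge2$, let $0<\eta<1$, and let $f\colon\F_q^n\to\F_q$ have degree $j<\ch(\F_q)$. Then $\chi(f)=\sum_ic_i\chi(P_i)+u$, where $\deg(P_i)<d$, $\sum_i|c_i|\le\eta^{-O_j(1)}$ and $\norm{u}_{U^d}\le\eta$.
\end{lemma}
\begin{proof}
We induct on $j$. The claim is trivial if $j<d$ or $\norm{\chi(f)}_{U^d}\le\eta$. Otherwise, by the monotonicity of Gowers norms, the $j$-linear form $\D^jf$ has bias at least $\eta^{2^j}$. Apply Theorem~\ref{thm:CY}, restrict to the diagonal and divide by $j!$. This writes the degree-$j$ part of $f$ as $\sum_{i=1}^\rho\alpha_i\beta_i$, with factors of degree below $j$ and $q^\rho\le\eta^{-O_j(1)}$. The Fourier coefficients of $(a,b)\mapsto\chi(a\cdot b)$ on $\F_q^{2\rho}$ have $\ell^1$ norm $q^\rho$. Hence $\chi(f)$ is a combination of phases of degree below $j$ with coefficients of $\ell^1$ norm at most $q^\rho$. Apply the induction hypothesis to each of them, with $\eta q^{-\rho}$ in place of $\eta$.
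\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Put $g=\chi(f)$ and $\delta=\norm{g}_{U^d}$. We may assume $j:=\deg(f)\ge d\ge2$. A nonzero $j$-linear form has bias at most $1-2^{-j}$, so $\delta\le\norm{g}_{U^j}$ is bounded away from $1$. It thus suffices to obtain correlation $(\delta/2)^{O_k(1)}$.

Apply Lemma~\ref{lemma:decomp} with $\eta=\delta/2^{d+2}$, and put $S=g-u$. In the Gowers inner product $\gen{g,\ldots,g}=\delta^{2^d}$, replace all entries but the first by $S$. By the Cauchy--Schwarz--Gowers inequality,
\[|\gen{g,S,\ldots,S}|\ge\delta^{2^d}-\delta\big((\delta+\eta)^{2^d-1}-\delta^{2^d-1}\big)\ge\delta^{2^d}/2.\]
Expanding $S$, we find polynomials $P_\omega$ of degree below $d$ with
\[\Big|\Exp_{x,v_1,\ldots,v_d}\chi\Big(f(x)-\sum_{0\ne\omega\in\{0,1\}^d}P_\omega(x+\omega\cdot v)\Big)\Big|\ge(\delta/2)^{O_k(1)}.\]
Fixing the best $v_1,\ldots,v_d$ completes the proof.
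\end{proof}

\section{Eliminating equations}\label{sec:elim}

In this section we work over $\F_q$. The construction is due to Chen and Ye~\cite[Section~4]{CY26}, who build on the differential Schur complement of Moshkovitz and Zhu~\cite{MZ26}. We give proofs because we must keep track of the ideals in which the corrections lie, and of the number of base points that work.

An \emph{equation} is a multilinear form in a nonempty proper subset of the vector variables, called its \emph{support}. For a system (finite set) of equations $\Gamma$, let $\Z(\Gamma)$ be its zero set. Let $\gen{\Gamma}$ be the space of sums $\sum_{\gamma\in\Gamma}\gamma g_\gamma$, where $g_\gamma$ is multilinear in the variables outside the support of $\gamma$. For a point $a$, the system of \emph{slices} $\Gamma[a]$ consists of the equations obtained from some $\gamma\in\Gamma$ by substituting the coordinates of $a$ for some, possibly none but not all, of its variables. For a tuple of points, put $\Gamma[\ba]=\Gamma[a_1][a_2]\cdots$. Note that $|\Gamma[a]|=O(|\Gamma|)$.

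Split the variables into $x=(x_1,\ldots,x_n)\in X$ with $n\ge0$, a single variable $y\in Y$, and a nonempty group $z$. Let $\Gamma$ be a system on $X$. A \emph{maximizer} of a multiaffine matrix $B(x)$ is a point of $\Z(\Gamma)$ at which $B$ attains its largest rank on $\Z(\Gamma)$. Denote this rank by $b$.

\begin{lemma}\label{lemma:max}
The maximizers form at least a $q^{-n(|\Gamma|+b)}$ fraction of $X$.
\end{lemma}
\begin{proof}
Fix a $b\times b$ minor that is nonzero somewhere on $\Z(\Gamma)$, and let $S\sub\Z(\Gamma)$ be the set where it is nonzero. A line through a point of $S$ meets $\Z(\Gamma)$ in a subspace of codimension at most $|\Gamma|$. On this subspace the minor is a nonzero function of degree at most $b$, so it is nonzero on at least a $q^{-b}$ fraction. Now vary the $n$ coordinates one at a time.
\end{proof}

Let $B$ be a system of equations that involve $y$ and not $z$, viewed as a matrix $B(x)$ with rows in $Y^*$, and let $a$ be a maximizer. By some fixed rule, choose $b$ rows $B'$ of $B$ and a linear $\iota\colon\F_q^b\to Y$ with $B'(a)\iota=\mathrm{id}$. Then
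\[P(x)=\mathrm{id}-\iota\,(B'(x)\iota)^{-1}B'(x)\]
is a projection onto $\ker B'(x)$, rational in $x$ and regular at $a$. Write $a+ux=(a_i+u_ix_i)_{i\le n}$ for scalar indeterminates $u_i$. For a multilinear form $T$, define
\[\Pi T(x,y,z)=\text{the coefficient of $u_1\cdots u_n$ in }\ T\big(a+ux,\,P(a+ux)y,\,z\big).\]
This is again a multilinear form. The linear operator $\Pi$ depends only on $B$ and $a$, not on $\Gamma$.

\begin{lemma}[projection lemma]\label{lemma:proj}
The operator $\Pi$ has the following properties.
\begin{enumerate}
\item[(i)] $T-\Pi T\in\gen{B'[a]}$ for every $T$. In particular, $\PR(T-\Pi T)=O(b)$.
\item[(ii)] $\Pi\gen{\gamma}\sub\gen{\gamma[a]}$ if $\gamma\in\Gamma$, and also if $\gamma$ involves some variable of $z$ but not $y$.
\item[(iii)] Let $2n<m\le q$ and $x\in\Z(\Gamma[a])$. There is a subspace $Y_x\sub Y$ of codimension $O(b/m)$ such that for each $y\in Y_x$ we can write $\Pi T(x,y,\cdot)=\sum_\nu T(x^\nu,y^\nu,\cdot)$, using at most $2^nm$ points $(x^\nu,y^\nu)\in\Z(\Gamma\cup B)$.
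\end{enumerate}
\end{lemma}

In particular, taking $m=q$ (if $q>2n$) gives
\begin{equation}\label{eq:kill}
T\in\gen{B}\text{ and }x\in\Z(\Gamma[a])\quad\Longrightarrow\quad\text{the map }y\mapsto\Pi T(x,y,\cdot)\text{ has rank }O(b/q).
\end{equation}

\begin{proof}
For (i), the expression $T(x,y-P(x)y,z)$ has the form $\sum_{\beta\in B'}\beta(x,y)g_\beta(x,z)$ with $g_\beta$ regular at $a$. Substitute $a+ux$ and use the product rule, noting that each nonzero coefficient of $\beta(a+ux,y)$ is a slice of $\beta$. Part (ii) follows in the same way; when $\gamma\in\Gamma$, the constant coefficient is $\gamma(a)=0$.

For (iii), the coefficient of $u_1\cdots u_n$ in a power series $f(u)$ equals $\sum_{J\sub[n]}(-1)^{n-|J|}[\xi^n]f(\xi1_J)$, where $[\xi^n]$ extracts a coefficient. So it suffices to treat one $J$. Put $x(\xi)=a+(\xi1_J)x$, and note that $x(c)\in\Z(\Gamma)$ for all $c\in\F_q$. Fix $S\sub\F_q$ of size $m$. Let $W$ be the space of $Y^*$-valued polynomials $\lambda(\xi)$ of degree at most $n$. Let $W_0$ consist of those for which $\lambda(c)$ vanishes on $\ker B(x(c))$ for every $c\in S$, and let $\Lambda(\xi)$ be a matrix whose rows form a basis of $W_0$.

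Let $b'$ be the rank of $\Lambda$ over $\F_q(\xi)$. The rows of $B'(x(\xi))$ lie in $W_0$, so $b'\ge b$ and $\Lambda(\xi)P(x(\xi))$ has rank $b'-b$. For $c\in S$ the rank of $\Lambda(c)$ is at most $b$. So a nonzero $b'\times b'$ minor of $\Lambda$, which has degree at most $nb'$, vanishes to order at least $b'-b$ at each $c\in S$. Thus $m(b'-b)\le nb'$, which gives $b'-b=O(b/m)$. A matrix of rank $b'-b$ over $\F_q[[\xi]]$ factors through $\F_q[[\xi]]^{b'-b}$, so $[\xi^n]\Lambda(\xi)P(x(\xi))$ has rank at most $(n+1)(b'-b)$.

If $y$ is in the kernel of this last matrix, then the functional $\lambda\mapsto[\xi^n]\lambda(\xi)P(x(\xi))y$ on $W$ vanishes on $W_0$. It is therefore a combination of the functionals defining $W_0$; that is, it equals $\lambda\mapsto\sum_{c\in S}\lambda(c)y^c$ for some $y^c\in\ker B(x(c))$. Apply this to $\lambda(\xi)=T(x(\xi),\cdot,z)$.
\end{proof}

\begin{proposition}[approximate ideal membership]\label{prop:ideal}
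Let $s\ge r\ge1$ and $q\ge(2s/r)^C$, with $C=C(n)$ large enough. Let $\Gamma$ be a system of at most $s$ equations on $X$. Let $T(x,y,z)$ be multilinear, with $y,z$ single variables, and suppose that $T(x,\cdot,\cdot)$ has rank at most $r$ for all $x\in\Z(\Gamma)$. Then for at least a $q^{-O(s)}$ fraction of the tuples $\ba\in X^{n+1}$, the form $T$ is within partition rank $O(r)$ of $\gen{\Gamma[\ba]}$.
\end{proposition}

The proposition also applies when $y$ and $z$ are groups of variables: replace each group by one variable ranging over the tensor product.

\begin{proof}
Put $\mu=\lceil(2n+1)s/r\rceil$, so that $q\ge\mu^{2^n}$. For $j=n,\ldots,0$ we construct a form $T_j$ and a system $\Gamma_j$ on $x_1,\ldots,x_j$, consisting of $O(s)$ iterated slices of $\Gamma$, such that
\begin{equation}\label{eq:inv}
\AR(T_j(x_1,\ldots,x_j,\cdot))=O(r\mu^{1-2^j})\quad\text{ on }\Z(\Gamma_j).
\end{equation}
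First apply Lemma~\ref{lemma:proj} with $B$ the matrix $T(x,\cdot,\cdot)$, and put $T_n=\Pi T$ and $\Gamma_n=\Gamma[a]$. Then $\PR(T-T_n)=O(r)$, and~(\ref{eq:inv}) follows from~(\ref{eq:kill}).

Given $T_j$ with $j\ge1$, let $B$ consist of the equations of $\Gamma_j$ involving $x_j$, and let $\Gamma'$ consist of the others. Apply Lemma~\ref{lemma:proj} to $B$ and $\Gamma'$, with $(x_1,\ldots,x_{j-1})$ and $x_j$ in the roles of $x$ and $y$, and with $m=\mu^{2^{j-1}}$. Put $T_{j-1}=\Pi T_j$ and $\Gamma_{j-1}=\Gamma'[a]$. By (iii), the subadditivity of $\AR$, and the nonnegativity of $\Exp\chi$ for multilinear forms, on $\Z(\Gamma_{j-1})$ we have
\[\AR(T_{j-1}(x_1,\ldots,x_{j-1},\cdot))\le O(s/m)+O(mr\mu^{1-2^j})=O(r\mu^{1-2^{j-1}}).\]
At the end, $\PR(T_0)=O(r)$ by Theorem~\ref{thm:CY}. By (i), $T_n-T_0\in\gen{\Gamma[\ba]}$, where $\ba$ lists the $n+1$ maximizers, padded arbitrarily to points of $X$. By Lemma~\ref{lemma:max}, each had at least a $q^{-O(s)}$ fraction of valid choices.
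\end{proof}

\section{Rank reduction}\label{sec:rank}

In this section we trade density for rank.

\begin{proposition}[rank reduction]\label{prop:rank}
Let $0<\eps\le1/p$ and $r\ge1/\eps$, and let $(\phi,\T)$ be an $(r,r)$-approximate homomorphism. There is an $\big(\eps^{-O(1)}r,\,O(\eps\log(1/\eps)r)\big)$-approximate homomorphism $(\phi',\T')$ with $\T'\sub\T$ and $\PR(\phi_i(x)-\phi_i'(x))\le\eps^{-O(1)}r$ for all $i$ and $x$.
\end{proposition}

\subsection{Negligible forms}

Throughout this section, a quantity is \emph{moderate} if it is at most $\eps^{-O(1)}r$, and a set is \emph{dense} if it is $\eps^{-O(1)}r$-dense. The proof has $O(1)$ steps, and the implied constants may grow at each of them.

We extend the scalars of $V_1,\ldots,V_k$, but not of $G$, to a field $\F_q$. All systems below have moderate size, with an exponent that does not depend on $q$. We can therefore fix $q=\eps^{-O(1)}$ so large that Proposition~\ref{prop:ideal} always applies with a rank bound of order $\eps r$, and that the rank in~(\ref{eq:kill}) is always $O(\eps r)$. A fraction $q^{-s}$ with $s$ moderate is then dense.

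We consider forms that depend on a parameter $\omega$ in a dense set $\Omega$. If each $\omega\in\Omega$ has a dense set of valid choices of some auxiliary point, then by averaging one choice is valid on a dense subset of $\Omega$. We refer to this as \emph{fixing} the point.

\begin{definition}
Let $\cP$ be a family of nonempty subsets of $[k-1]$, closed under taking nonempty subsets. Systems $(\Gamma_\omega)_{\omega\in\Omega}$ not involving $y_k$ are \emph{$\cP$-admissible} if each $\Gamma_\omega$ is the union of:
\begin{itemize}
\item a moderate number of \emph{constant} equations, which do not depend on $\omega$,
\item a moderate number of equations with supports in $\cP$, and
\item $O(\eps r)$ \emph{exceptional} equations.
\end{itemize}
Forms $T_\omega\in M$ are \emph{$\cP$-negligible} if $T_\omega\in\gen{\Gamma_\omega}$ for some $\cP$-admissible systems.
\end{definition}

Forms of partition rank $O(\eps r)$ are negligible, and so are sums of $O(1)$ negligible forms. Slicing at $O(1)$ points that do not depend on $\omega$ preserves admissibility. So, fixing $\ba$ in Proposition~\ref{prop:ideal}, we get the following.

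\begin{observation}\label{obs:neg}
Split the variables into groups $x,y,z$, with $y$ and $z$ nonempty. Suppose that $\Gamma_\omega$ are admissible systems on $x$, and that the matrix $T_\omega(x,\cdot,\cdot)$ has rank $O(\eps r)$ on $\Z(\Gamma_\omega)$. Then there is one tuple $\ba$ of $O(1)$ points such that, on a dense subset of $\Omega$, the form $T_\omega$ is within partition rank $O(\eps r)$ of $\gen{\Gamma_\omega[\ba]}$. In particular, $T_\omega$ is negligible there.
\end{observation}

We will shrink $\cP$ one set at a time. For the next two lemmas, let $I$ be a maximal member of $\cP$, and put $\cP'=\cP\setminus\{I\}$ and $S=[k-1]\setminus I$. An \emph{$I$-space} is a subspace $U\sub M_I$ of moderate dimension. Write $T\equiv T'$ if $T-T'$ is $\cP'$-negligible, and $T\prec U$ if $T\equiv T'$ for some $T'\in\gen{U}$. Thus $\cP$-negligible forms satisfy $T_\omega\prec U_\omega$ for some $I$-spaces $U_\omega$.

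The first lemma removes a superfluous parameter from an $I$-space. It is similar in spirit to the sunflower arguments of~\cite{GTZ12}, and takes the place of the covering lemma of~\cite{GP26}.

\begin{lemma}[freezing lemma]\label{lemma:freeze}
Let $\Omega$ be a dense set of pairs $\omega=(\sigma,\tau)$, and let $U(\sigma)$ and $U'(\sigma,\tau)$ be $I$-spaces. Suppose that $T_\omega\prec U(\sigma)$ and $T_\omega\prec U'(\sigma,\tau)$ on $\Omega$. Then there are $\tau_1,\ldots,\tau_m$, with $m\le\eps^{-O(1)}$, such that
\[T_\omega\prec\sum_{l=1}^mU'(\sigma,\tau_l)\quad\text{ on a dense subset of }\Omega.\]
\end{lemma}
\begin{proof}
Subtracting negligible forms, we may assume that $T=T_\omega$ lies in $\gen{U(\sigma)}$ and that
\begin{equation}\label{eq:rep}
T\in\gen{U'(\omega)}+\sum_{\gamma\in\Gamma_\omega}\gamma g_\gamma
\end{equation}
with $\cP'$-admissible $\Gamma_\omega$. Let $\Gamma_\omega'$ consist of the equations of $\Gamma_\omega$ supported in $S$. Choose an integer $1\le N\le\eps^{-O(1)}$ with $\dim U(\sigma)\le N\eps r$ for all $\sigma$.

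We first find, on a dense subset of $\Omega$, subspaces $W(\omega)\sub U(\sigma)$ and $\cP'$-admissible systems $\Sigma_\omega$ \emph{with no exceptional equations} such that
\begin{equation}\label{eq:W}
T_\omega\prec W(\omega)\quad\text{ and }\quad\gen{W(\omega)}\sub\gen{U'(\omega)}+\gen{\Sigma_\omega}.
\end{equation}
For $w\in\Z(\Gamma'_\omega)\sub V_S$, consider the linear map $T_w\colon V_k\to U(\sigma)$ given by $h\mapsto T(\cdot,w,h)$. Let $H_w\sub V_k$ be the common kernel of the functionals $g_\gamma(w,\cdot)$, over the exceptional $\gamma$ whose support contains $I$. Its codimension is $O(\eps r)$. Substitute $w$ and $h\in H_w$ into~(\ref{eq:rep}). No member of $\cP'$ contains $I$. Therefore $T_wh$ is the sum of an element of $U'(\omega)$ and of multiples of slices $\gamma(\cdot,w)$ of two kinds: slices of constant equations, and slices whose support is a proper subset of $I$.

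Put $W_0=0$. For $j=1,\ldots,N$, let $w_j\in\Z(\Gamma'_\omega)$ be a maximizer of $T_w\colon V_k\to U(\sigma)/W_{j-1}$, and put $W_j=W_{j-1}+T_{w_j}H_{w_j}$. By Lemma~\ref{lemma:max} we may fix $(w_1,\ldots,w_N)$. Put $W(\omega)=W_N$, and let $\Sigma_\omega$ consist of the slices of the two kinds at these $N$ points. Those of the first kind are now constant, and those of the second have supports in $\cP'$. This gives the inclusion in~(\ref{eq:W}).

Some step $j$ increases the dimension by at most $\eps r$. By the choice of $w_j$, the map $T_w$ has rank $O(\eps r)$ modulo $W_{j-1}$, and hence modulo $W(\omega)$, for every $w\in\Z(\Gamma'_\omega)$. Let $T'$ be obtained from $T$ by applying to its factors in $U(\sigma)$ a projection with kernel $W(\omega)$. Then $T-T'\in\gen{W(\omega)}$, and $T'$ is negligible on a dense set $\Omega'$ by Observation~\ref{obs:neg}. This proves~(\ref{eq:W}) on $\Omega'$.

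By convexity, the set of tuples $(\sigma,\tau_1,\ldots,\tau_N)$ with all $(\sigma,\tau_l)\in\Omega'$ is dense. For each such tuple the spaces $W(\sigma,\tau_l)$ all lie in $U(\sigma)$. So for some $m<N$, the space $W(\sigma,\tau_{m+1})$ has dimension at most $\eps r$ modulo $\sum_{l\le m}W(\sigma,\tau_l)$. By averaging, fix $m$ and all the $\tau_l$ other than $\tau=\tau_{m+1}$. On a dense subset of $\Omega'$ we obtain $T_\omega\prec\sum_{l\le m}W(\sigma,\tau_l)$. The union of the systems $\Sigma_{(\sigma,\tau_l)}$ is admissible, as they have no exceptional equations, so~(\ref{eq:W}) completes the proof.
\end{proof}

\subsection{Rank reduction: Proofs}

By a \emph{correction} of $(\phi,\T)$ we mean a pair $(\phi',\T')$ in which $\T'\sub\T$ is dense and all the forms $\phi_i(x)-\phi_i'(x)$ have moderate partition rank.

\begin{lemma}\label{lemma:level}
If $\T$ is dense and $\partial\phi$ is $\cP$-negligible on $\T$, then there is a correction $(\phi',\T')$ with $\partial\phi'$ being $\cP'$-negligible on $\T'$.
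\end{lemma}
\begin{proof}
Choose $I$-spaces with $\partial\phi(t)\prec U(t)$. Spaces and correction terms are taken to be zero wherever we have not defined them.

\emph{Step 1: differences.} View $\T$, of density $\delta$, as a bipartite graph on the pairs $(x_1,x_2)$. By dependent random choice, as in~\cite[Section~7]{Gow01}, there is a dense set of left vertices, each of degree at least $\delta|G|/2$, any two of which are joined by a dense set of walks of length four.\footnote{Delete the left vertices of smaller degree. Call a pair bad if it has fewer than $\delta^2|G|/128$ common neighbors. For the neighborhood $A$ of a random right vertex, $\Exp(|A|^2-16\cdot\#\{\text{bad pairs in }A^2\})\ge\delta^2|G|^2/8$. Fix $A$ attaining this bound, and keep its vertices that have at most $|A|/4$ bad partners in $A$.} Let $a,u,c,v,b$ be such a walk, and let $z_1,\ldots,z_4$ be the third coordinates of its four triples. Then $z_4=z_1-z_2+z_3+(a-b)$, and given $a,b$ the walk is determined by $z=(z_1,z_2,z_3)$. The alternating sum of the four defects is
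\[\phi_1(a)-\phi_1(b)+\phi_3(z_1)-\phi_3(z_2)+\phi_3(z_3)-\phi_3(z_4)=\phi_1(a)-\phi_1(b)-\psi_z(a-b),\]
for a map $\psi_z$ depending only on $z$. Restrict $x_1$ to this set of vertices, and then repeat the argument for $x_2$ and for $x_3$.

Now take three of the remaining triples, $\omega=(t^0,t^1,t^2)$ with $t^j=(x_1^j,x_2^j,x_3^j)$. Fix $z$ for each of the nine pairs $(x_i^j,x_i^{j'})$ with $j<j'$. We get a dense set $\Omega\sub\T^3$, maps $\psi_i^{jj'}$, and $I$-spaces such that on $\Omega$,
\[D_i^{jj'}:=\phi_i(x_i^j)-\phi_i(x_i^{j'})-\psi_i^{jj'}(x_i^j-x_i^{j'})\ \prec\ U_i^{jj'}(x_i^j,x_i^{j'}).\]
The four forms
\begin{equation}\label{eq:four}
D_i^{01}+D_i^{12}-D_i^{02}\quad(i=1,2,3),\qquad\partial\phi(t^0)-\partial\phi(t^1)-\sum_iD_i^{01}
\end{equation}
depend only on the differences $t^j-t^{j'}$, since all values of the $\phi_i$ at the points $x_i^j$ cancel.

\emph{Step 2: projection.} From now on the parameter is $(t^0,t^1,t^2,u)$, where $u$ is a triple such that both $\omega$ and $\bar\omega=(t^0+u,t^1+u,t^2+u)$ lie in $\Omega$. These parameters form a dense set by Cauchy--Schwarz. The forms~(\ref{eq:four}) can be computed at $\bar\omega$. So, up to negligible forms, they are sums of a moderate number of products $f(y_I)\beta(y_S,y_k)$ that depend only on $\bar\omega$. Let $B(\bar\omega)$ be the system of all these $\beta$.

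Let $\Gamma$ be a $\cP'$-admissible system accounting for all the negligible forms above, at both $\omega$ and $\bar\omega$. Apply Lemma~\ref{lemma:proj} with $(x,y,z)=(y_S,y_k,y_I)$ to $B(\bar\omega)$ and to the equations of $\Gamma$ supported in $S$, and fix the maximizer using Lemma~\ref{lemma:max}. The resulting operator $\Pi$ depends only on $\bar\omega$. By (ii), it maps $\gen{\Gamma}$ to negligible forms and preserves $\gen{U}$ for every $I$-space $U$. Hence
\begin{equation}\label{eq:kept}
\Pi\partial\phi(t^j)\prec U(t^j)\quad\text{ and }\quad\Pi D_i^{jj'}\prec U_i^{jj'}(x_i^j,x_i^{j'}).
\end{equation}
By~(\ref{eq:kill}) and Observation~\ref{obs:neg}, on a dense set $\Pi$ maps the forms~(\ref{eq:four}) to negligible forms:
\begin{equation}\label{eq:killed}
\Pi D_i^{01}\equiv\Pi D_i^{02}-\Pi D_i^{12}\quad\text{ and }\quad\Pi\partial\phi(t^0)\equiv\Pi\partial\phi(t^1)+\sum_i\Pi D_i^{01}.
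\end{equation}

\emph{Step 3: separating the two points.} By~(\ref{eq:kept}) and~(\ref{eq:killed}),
\[\Pi D_i^{01}\prec U_i^{01}(x_i^0,x_i^1)\quad\text{ and }\quad\Pi D_i^{01}\prec U_i^{02}(x_i^0,x_i^2)+U_i^{12}(x_i^1,x_i^2).\]
Apply Lemma~\ref{lemma:freeze} with $\sigma=(t^0,t^1)$ and $\tau=(t^2,u)$, for $i=1,2,3$ in turn. It replaces $x_i^2$ by constants, so there are $I$-spaces $W_i(x)$ and $W'_i(x)$ such that, on a dense set,
\[\Pi D_i^{01}\equiv E_i+E_i'\quad\text{ with }\quad E_i\in\gen{W_i(x_i^0)},\quad E_i'\in\gen{W'_i(x_i^1)}.\]
The pair $(\bar\omega,x_i^0)$ determines $x_i^1$ and $\Pi D_i^{01}$. So we may choose $E_i=E_i(\bar\omega,x_i^0)$ and $E_i'$ to depend on this pair alone.

\emph{Step 4: the correction.} Put $T=\Pi\partial\phi(t^0)-\sum_iE_i$. By~(\ref{eq:killed}) we also have $T\equiv\Pi\partial\phi(t^1)+\sum_iE'_i$. Therefore
\[T\prec U(t^0)+\sum_iW_i(x_i^0)\quad\text{ and }\quad T\prec U(t^1)+\sum_iW'_i(x_i^1).\]
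Apply Lemma~\ref{lemma:freeze} with $\sigma=t^0$ and $\tau=(t^1,t^2,u)$. The second space depends only on $\tau$, so it is replaced by a constant space. Thus $T\equiv0$ on a dense set. The parameter is equivalent to $(\bar\omega,t^0)$ by a linear change of variables, so for some $\bar\omega$ this holds for a dense set $\T'$ of triples $t^0\in\T$. For this $\bar\omega$, define $\phi_i'(x)=\Pi\phi_i(x)-E_i(\bar\omega,x)$. Then $\partial\phi'(t^0)=T$, and $(\phi',\T')$ is a correction by Lemma~\ref{lemma:proj}(i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Initially $\partial\phi$ is $\cP$-negligible for the family of all nonempty subsets of $[k-1]$. Repeated use of Lemma~\ref{lemma:level} brings us to $\cP=\emptyset$. That is, after a correction, every defect is within partition rank $O(\eps r)$ of $\gen{\Sigma}$, for one system $\Sigma$ of moderate size on $y_1,\ldots,y_{k-1}$.

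We remove the variables from $\Sigma$ one at a time. Suppose that $\Sigma$ involves only $y_1,\ldots,y_j$, where $1\le j<k$. Let $B$ consist of its equations that involve $y_j$, and let $\Sigma'$ consist of the others. From each of the $O(\eps r)$ additional products in $\partial\phi(t)$, take the factor that does not involve $y_j$. This gives a system $\Sigma_t$ with
\[\partial\phi(t)\in\gen{B}+\gen{\Sigma'\cup\Sigma_t}.\]
Apply Lemma~\ref{lemma:proj} with $x=(y_1,\ldots,y_{j-1})$ and $y=y_j$ to $B$ and to the equations of $\Sigma'\cup\Sigma_t$ supported in $[j-1]$. Fix the maximizer, so that $\Pi$ does not depend on $t$. Use part (ii) of that lemma for the second summand, and~(\ref{eq:kill}) with Observation~\ref{obs:neg} for the first. On a dense set, $\Pi\partial\phi(t)$ is then within partition rank $O(\eps r)$ of $\gen{\Sigma'[\ba]}$, for one tuple $\ba$ of $O(1)$ points. Replace each $\phi_i$ by $\Pi\phi_i$, which is a correction, and replace $\Sigma$ by $\Sigma'[\ba]$. After $k-1$ rounds $\Sigma$ is empty, and the defects have partition rank $O(\eps r)$.

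To return to $\F_p$, apply to all coefficients an $\F_p$-linear map $\lambda\colon\F_q\to\F_p$ with $\lambda(1)=1$. This fixes the original maps $\phi_i$. It multiplies partition ranks by at most $\log q=O(\log(1/\eps))$, as one sees by expanding one factor of each product in an $\F_p$-basis of $\F_q$.
\end{proof}

\section{Density amplification}\label{sec:density}

In this section we show that low density affects the argument of $F_k$ only logarithmically.

\begin{proposition}[density amplification]\label{prop:density}
Let $N=2^n$ with $n\ge1$, and let $r\ge1$. Every $(Nr,r)$-approximate homomorphism into $k$-linear forms is $\rho$-linearizable with
\[\rho=O\big(n^2Nr+F_k(O(n^2r))\big).\]
\end{proposition}

We will decode one coordinate of a direct product by conditioning on the inputs and outputs at a random set of other coordinates. This idea comes from direct product testing (e.g.,~\cite{IKW12}).

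\subsection{Stars and submodular functions}

A \emph{star} in a product of $m$ spaces is a tuple of points $(y^v)_{-m\le v\le m}$ such that, for each $j\in[m]$, the points $y^0,y^j,y^{-j}$ agree outside coordinate $j$ and form a triple in coordinate $j$. Its \emph{center} is $y^0$. The stars form a vector space, and each $y^v$ is a surjective linear function on it. A tuple $(h^v)$ of elements of $H$ is \emph{balanced} if $h^0+h^j+h^{-j}=0$ for all $j$. For example, the values of a multilinear map on a star are balanced.

\begin{lemma}\label{lemma:stars}
Let $r\ge1$ and $\psi^v\colon G_1\times\cdots\times G_k\to H$ for $|v|\le k$. Suppose that $(\psi^v(y^v))_v$ is balanced for every star in an $r$-dense set. Then $\psi^0$ is a Freiman multihomomorphism on an $O(r)$-dense set of centers of these stars.
\end{lemma}
\begin{proof}
On each line, in direction $j$ say, we build a list of affine maps. Call a point of the line \emph{matched} if $\psi^0$ agrees there with a map in the list. Consider the triples on the line whose first point is unmatched and on which $(\psi^0,\psi^j,\psi^{-j})$ has zero defect. As long as they have density at least $p^{-r}/2k$, Theorem~\ref{thm:PFR} supplies a map matching an $O(r)$-dense set of new points. So the process ends with a list of length $p^{O(r)}$.

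At least half of the given stars now have a center that is matched in all $k$ directions. Choose a random map from each list, independently, and keep the centers at which $\psi^0$ agrees with all $k$ chosen maps. Each of the centers just found is kept with probability $p^{-O(r)}$.
\end{proof}

Identify $[N]$ with $\{0,1\}^n$. A \emph{half-cube} is one of the $2n$ sets obtained by fixing one bit. The next lemma, which lets us control a random subset of $[N]$ using only these $2n$ sets, is Razborov's bound on submodular complexity measures.

\begin{lemma}[Razborov~\cite{Raz92}]\label{lemma:Raz}
Let $w$ be a nonnegative submodular function on the subsets of $[N]$, with $w\le b$ on half-cubes. Then $\Exp w(Q)\le(n+1)b$ for a uniformly random $Q\sub[N]$, and $w(\{l\})\le nb$ for every $l$.
\end{lemma}
\begin{proof}
Both $w(Q\cap Q')$ and $w(Q\cup Q')$ are at most $w(Q)+w(Q')$, which gives the second claim. Let $Q_j$ be a uniformly random set among those that depend only on the first $j$ bits. Submodularity gives $w(\emptyset)+w([N])\le2b$, so $\Exp w(Q_0)\le b$. If $Q,Q'$ are independent copies of $Q_j$ and $X$ is a half-cube for bit $j+1$, then $Q_{j+1}$ is distributed as
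\[(Q\cap X)\cup(Q'\cap X^c)=(Q\cup X^c)\cap(Q'\cup X).\]
Adding the bounds from these two expressions,
\[2\Exp w(Q_{j+1})\le\Exp\big(w(Q\cap X)+w(Q\cup X)+w(Q\cap X^c)+w(Q\cup X^c)\big)\le2\Exp w(Q_j)+2b.\qedhere\]
\end{proof}

We write $\Ent$ for entropy. For a random element $X$ of a vector space $E$, its \emph{deficiency} is $\Def(X\mid Y)=\dim E-\Ent(X\mid Y)\ge0$. Deficiency does not increase under surjective linear maps, and
\[\Def(X\mid Y)\le\Def(X\mid Y,Z)\le\Def(X\mid Y)+\Ent(Z\mid Y),\qquad\sum_l\Def(X_l\mid Y)\le\Def((X_l)_l\mid Y).\]

\subsection{Density amplification: Proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Put $s=Nr$, $V=V_{[k-1]}$ and $H=V_k^*$. Regard $\phi_i(x)$ as a multilinear map $\phi_i(x,\cdot)\colon V\to H$. We write $\y=(y_l^v)$ for a tuple of $N$ stars $\y_l$ in $V$, and use a subscript $Q\sub[N]$ for restriction to the indices $l\in Q$.

\emph{Step 1: one application of Theorem~\ref{thm:PFR} for $N$ stars.} For $t\in\T$, the zero set $Z$ of $\partial\phi(t)$ in $V$ is $r$-dense. If $y^0,y^j\in Z$ then $y^{-j}\in Z$. So the stars in $Z$ have density $\Exp_y1_Z(y)\prod_j\alpha_j(y)$, where $\alpha_j(y)$ is the density of $Z$ on the line through $y$ in direction $j$. By Jensen's inequality, $\Exp_{y\in Z}\log\alpha_j(y)\ge-r$, and hence these stars are $kr$-dense.

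It follows that for each $\y$ in an $O(s)$-dense set $\mathcal{Y}$, the three maps $x\mapsto(\phi_i(x,y_l^v))_{l,v}$ have zero defect on an $O(s)$-dense subset of $\T$. They take values in the space of $N$-tuples of balanced tuples. By Theorem~\ref{thm:PFR}, there are a linear map $\Lambda_\y$ from $G$ to that space and an $O(s)$-dense set $A_\y\sub\T_1$ such that
\begin{equation}\label{eq:Lambda}
\phi_1(x,y_l^v)-(\Lambda_\y x)_l^v\ \text{ is constant on }x\in A_\y,\text{ for all }l,v.
\end{equation}

\emph{Step 2: a random subspace.} Choose $\y\in\mathcal{Y}$ and then $x^*\in A_\y$ uniformly. For each of the $O(n)$ pairs $\tau=(v,Q)$ with $Q$ a half-cube, let $\y^\tau$ be a fresh, conditionally independent copy of $\y$ given $(x^*,y_Q^v)$. The tuple $(x^*,\y,(\y^\tau)_\tau)$ lies in the vector space defined by the conditions $(\y^\tau)_Q^v=y_Q^v$. Its deficiency there is $O(ns)$, because each copy adds at most $\Def(x^*,\y)=O(s)$. Let
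\[K=\{x\in G : (\Lambda_\y x)_Q^v=(\Lambda_{\y^\tau}x)_Q^v\text{ for all }\tau=(v,Q)\}.\]
The point $x^*$ lies in $A_\y$ and in every $A_{\y^\tau}$. By~(\ref{eq:Lambda}), the intersection of these sets is contained in a coset of $K$. Hence $\Exp\codim K=O(ns)$.

Let $t=(x_1,x_2,x_3)$ be a uniformly random triple in $K$, and put $z_i=\Lambda_\y x_i$. Then $\Def(t,\y,(\y^\tau)_\tau)\le b$ for some $b=O(ns)$. Define
\[h_i^v(Q)=\Ent(z_{i,Q}^v\mid x_i,y_Q^v).\]
If $Q$ is a half-cube and $\tau=(v,Q)$, then $z_{i,Q}^v$ is a function of $(x_i,\y)$ and also of $(x_i,\y^\tau)$. So $h_i^v(Q)$ is at most the mutual information of $\y$ and $\y^\tau$ given $(x_i,y_Q^v)$, which is at most $\Def(x_i,\y,\y^\tau)\le b$.

\emph{Step 3: isolating one star.} The function
\[w_i^v(Q)=\Ent(y_Q^v,z_{i,Q}^v\mid x_i)-|Q|\dim V+b\]
is submodular, and $h_i^v\le w_i^v\le h_i^v+b$. By Lemma~\ref{lemma:Raz}, both $\Exp_Qw_i^v(Q)$ and $w_i^v(\{l\})$ are $O(n^2s)$. Put $\xi_i^v(Q)=(x_i,y_Q^v,z_{i,Q}^v)$, and let $\Xi(Q)$ be the tuple of all the $\xi_i^v(Q)$. For every $Q$,
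\[\sum_{l\in Q}\big(w_i^v(Q)-w_i^v(Q\setminus\{l\})\big)\le w_i^v(Q)
\quad\text{ and }\quad
\sum_{l\notin Q}\Def(\y_l\mid\Xi(Q))\le b+\sum_{i,v}h_i^v(Q).\]
The first inequality is submodularity, and the second uses the properties of deficiency. Moreover, for $l\notin P$ the chain rule gives
\[\Ent(z_{i,l}^v\mid y_l^v,\xi_i^v(P))=w_i^v(P\cup\{l\})-w_i^v(P)+\Def(y_l^v\mid\xi_i^v(P)),\]
and the last term is at most $\Def(\y_l\mid\Xi(P))$. Choose $l\in[N]$ and then $P\sub[N]\setminus\{l\}$ uniformly. The expectation of any quantity $c(P,l)$ equals both $\frac2N\Exp_Q\sum_{l\notin Q}c(Q,l)$ and $\frac2N\Exp_Q\sum_{l\in Q}c(Q\setminus\{l\},l)$. So we can fix $P$ and $l$, and drop $P$ from the notation, such that
\begin{equation}\label{eq:entropy}
\Def(\y_l\mid\Xi)+\sum_{i,v}\Ent(z_{i,l}^v\mid y_l^v,\xi_i^v)=O(n^2s/N)=O(n^2r).
\end{equation}

\emph{Step 4: decoding.} For $(x,y,h)\in G\times V\times H$, let $\pi(x,y,h)$ be the fraction of all tuples $\y$ with $y_l^0=y$ that lie in $\mathcal{Y}$ and satisfy $(\Lambda_\y x)_l^0=h$. Bounding the entropy of $\y$ given $(x_1,y_l^0,z_{1,l}^0)$ by the logarithm of the size of its support,
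\[\Exp\log\big(1/\pi(x_1,y_l^0,z_{1,l}^0)\big)\le\Def(\y\mid x_1)+h_1^0(\{l\})=O(n^2s).\]
Call $(x,y,h)$ \emph{popular} if $\pi(x,y,h)\ge p^{-Cn^2s}$, where $C$ is a large constant.

Let $\mu_i^v(\cdot\mid y_l^v,\xi_i^v)$ be the conditional law of $z_{i,l}^v$, and let $\nu(\cdot\mid\Xi)$ be the conditional density of $\y_l$ with respect to the uniform distribution on stars. Put
\[W=\frac{1}{\nu(\y_l\mid\Xi)}\prod_{i,v}\mu_i^v(z_{i,l}^v\mid y_l^v,\xi_i^v).\]
Let $\mathcal{E}$ be the event that $W\ge p^{-Cn^2r}$ and $(x_1,y_l^0,z_{1,l}^0)$ is popular. We have $\Exp\log\max(\nu(\y_l\mid\Xi),1)\le\Def(\y_l\mid\Xi)+1$, so~(\ref{eq:entropy}) and Markov's inequality give $\P(\mathcal{E})\ge3/4$. Call a value of $\Xi$ \emph{good} if $\P(\mathcal{E}\mid\Xi)\ge1/2$; then $\Xi$ is good with probability at least $1/2$. Recall that $\Xi=\Xi(t,\y)$ is a function of $t$ and $\y$. We can thus fix an outcome $(K^*,\y^*)$ of $(K,\y)$, with $\codim K^*=O(ns)$, such that $\Xi(t,\y^*)$ is good for at least a quarter of the triples $t$ in $K^*$.

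Define random maps $\psi_i^v\colon K^*\times V\to H$ by drawing all their values independently, with
\[\psi_i^v(x,y)\sim\mu_i^v\big(\cdot\mid y,\ (x,(\y^*)_P^v,(\Lambda_{\y^*}x)_P^v)\big),\]
or $\psi_i^v(x,y)=0$ if the condition has probability zero. Fix a triple $t$ for which $\Xi_0=\Xi(t,\y^*)$ is good. Say that a star $(y^v)$ in $V$ \emph{succeeds} if, with positive probability,
\[\mathcal{E}\text{ holds},\quad\Xi=\Xi_0,\quad\y_l=(y^v),\quad\text{and}\quad z_{i,l}^v=\psi_i^v(x_i,y^v)\text{ for all }i,v.\]
The probability that the $\psi_i^v$ take any prescribed values at these points is the product appearing in $W$. So the expected fraction of stars that succeed is at least $\Exp(1_{\mathcal{E}}W\mid\Xi=\Xi_0)\ge p^{-Cn^2r}/2$.

We may therefore fix the $\psi_i^v$ so that an $O(n^2r)$-dense set of pairs $(t,(y^v))$ succeed. Such a pair is a star in $K^*\times V$, with points $(x_i,y^0)$ and $(x_1,y^v)$. The corresponding values of the $\psi_i^v$ are balanced, since $z_1+z_2+z_3=0$ and $(z_{1,l}^v)_v$ is balanced. By Lemma~\ref{lemma:stars}, $\psi_1^0$ is a Freiman multihomomorphism on an $O(n^2r)$-dense subset of $K^*\times V$, and $(x,y,\psi_1^0(x,y))$ is popular throughout this subset.

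\emph{Step 5: returning to $\phi_1$.} By the definition of $F_k$, there is a multiaffine map $\Phi$, which we extend to $G\times V$, such that $(x,y,\Phi(x,y))$ is popular on an $F_k(O(n^2r))$-dense subset of $K^*\times V$. Consequently, for some $\rho=F_k(O(n^2r))+O(n^2s)$ with $\rho\ge s$, the equality $(\Lambda_\y x)_l^0=\Phi(x,y_l^0)$ holds on a $\rho$-dense set of pairs $(x,\y)\in G\times\mathcal{Y}$.

For an $O(\rho)$-dense set of $\y\in\mathcal{Y}$, the affine map $x\mapsto(\Lambda_\y x)_l^0-\Phi(x,y_l^0)$ thus vanishes on an $O(\rho)$-dense set, and so takes only $p^{O(\rho)}$ values. By~(\ref{eq:Lambda}), for an $O(\rho)$-dense set of $y\in V$, the map $\phi_1(\cdot,y)-\Phi(\cdot,y)$ is constant on an $O(\rho)$-dense subset of $\T_1$. By averaging, there is $x'$ such that
\[\phi_1(x,y)=\Phi(x,y)+\phi_1(x',y)-\Phi(x',y)\]
on an $O(\rho)$-dense subset of $\T_1\times V$. Let $L(x)$ be the part of the right hand side that is $(k-1)$-linear in $y$. It is affine in $x$, and Lemma~\ref{lemma:zeros} gives $\PR(\phi_1(x)-L(x))=O(\rho)$ on an $O(\rho)$-dense subset of $\T_1$.
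\end{proof}

\section{Proof of Theorems~\ref{thm:PGI} and~\ref{thm:multi}}

\subsection{Freiman multihomomorphisms}

It remains to bound $F_k$ in terms of $R_k$. The passage to a family of multilinear maps indexed by one variable is also the starting point of~\cite{Mil26}.

\begin{lemma}\label{lemma:F-R}
Let $k\ge2$, and assume Theorem~\ref{thm:linear} for all smaller values of $k$. Then $F_k(r)=O(r+R_k(O(r)))$ for $r\ge1$.
\end{lemma}
\begin{proof}
Let $\phi$ be a Freiman multihomomorphism on an $r$-dense set $A\sub G\times V_{[k-1]}$. We maintain a parameter $\rho\ge1$, a downward closed family $\mathcal{Q}$ of subsets of $[k-1]$, a multiaffine map $\Phi$, a $\rho$-dense set $X\sub G$, and $\rho$-dense sets $A_x\sub\{y:(x,y)\in A\}$, such that
\[\phi(x,y)-\Phi(x,y)=\sum_{J\in\mathcal{Q}}\phi_x^J(y_J)\qquad(x\in X,\ y\in A_x)\]
for some multilinear maps $\phi_x^J$. By the bound on $F_{k-1}$, we can start with $\rho=O(r)$, $\Phi=0$ and $\mathcal{Q}$ the family of all subsets. We are done when $\mathcal{Q}$ is empty.

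Let $J\in\mathcal{Q}$ be maximal. By Cauchy--Schwarz, for an $O(\rho)$-dense set of quadruples in $X$ with $x_1-x_2+x_3-x_4=0$, the set $\bigcap_iA_{x_i}$ is $O(\rho)$-dense. The map $\sum_i(-1)^i\sum_{J'\in\mathcal{Q}}\phi_{x_i}^{J'}$ vanishes on this set. Suppose that $J\ne\emptyset$. Fixing the variables outside $J$ and applying Lemma~\ref{lemma:zeros}, we see that $\sum_i(-1)^i\phi_{x_i}^J$ has partition rank $O(\rho)$. Fix $x_4$ by averaging. The triples $(x_1,-x_2,x_3-x_4)$ then give an $(O(\rho),O(\rho))$-approximate homomorphism whose first map is $x\mapsto\phi_x^J$. So, with $\rho'=R_{|J|+1}(O(\rho))$, there is an affine $L$ such that on a $\rho'$-dense subset of $X$,
\[\phi_x^J(y_J)=L(x)(y_J)+\sum_{i\le\rho'}\gamma_{x,i}(y_{J_i})\,g_{x,i}(y_{J\setminus J_i}).\]
Here the $\gamma_{x,i}$ are scalar forms, the $g_{x,i}$ are $H$-valued, and the nonempty sets $J_i\sub J$ may depend on $x$. Add $L(x)(y_J)$ to $\Phi$, and restrict each $A_x$ to the most common value of $(\gamma_{x,i})_i$. This removes $J$ from $\mathcal{Q}$, with new parameter $\rho+\rho'$. If $J=\emptyset$, then $\sum_i(-1)^i\phi^J_{x_i}=0$, and Theorem~\ref{thm:PFR} removes $J$ with new parameter $O(\rho)$.

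Only the first step, $J=[k-1]$, involves $R_k$. Every later step multiplies $\rho$ by $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}, and hence of Theorem~\ref{thm:multi}]
We induct on $k$, the case $k=1$ being Theorem~\ref{thm:PFR}. Let $0<\eps\le1/p$ and $r\ge1/\eps$. Given an $(r,r)$-approximate homomorphism, apply Proposition~\ref{prop:rank}, and then apply Proposition~\ref{prop:density} to the result with $N=\eps^{-O(1)}$. This gives
\begin{equation}\label{eq:R-F}
R_k(r)\le\eps^{-O(1)}r+O\big(F_k(O(\eps\log^3(1/\eps)r))\big).
\end{equation}
Together with Lemma~\ref{lemma:F-R}, we obtain~(\ref{eq:rec}) for some $C=C(k,p)\ge1$.

Fix $\eps$ so small that $\theta:=C\eps\log^3(1/\eps)\le1/2C$. Put $K=\max\{2\eps^{-C},F_k(1/\eps)\}$, which is finite. Then $F_k(r)\le Kr$ for $1\le r\le1/\eps$. For larger $r$ we have $1\le\theta r\le r/2$, so by induction on $\lceil r\rceil$,
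\[F_k(r)\le\eps^{-C}r+CK\theta r\le Kr.\]
The bound on $R_k$ now follows from~(\ref{eq:R-F}) and monotonicity.
\end{proof}

\subsection{Main proof}

The deduction of Theorem~\ref{thm:PGI} follows~\cite{GM20}, and uses the symmetry argument of~\cite{GT08,Sam07}. We include it to confirm that all losses are polynomial.

\begin{proof}[Proof of Theorem~\ref{thm:PGI}]
We first show, by induction on $d$, that $\norm{g}_{U^d}\ge\delta$ with $0<\delta\le1/2$ implies $\norm{g}_{u^d}\ge\delta^{O(1)}$. The case $d=1$ is trivial and the case $d=2$ follows from Parseval's identity, so let $d\ge3$. Put $G=\F_p^n$ and $m=d-1$, and write $\D^*_h$ for the iterated derivative along a tuple $h$.

By the case $d=2$, for all $h$ in a set $A\sub G^{d-2}$ of density $\delta^{O(1)}$ there is a frequency $\phi(h)$ with $|\widehat{\D^*_hg}(\phi(h))|\ge\delta^{O(1)}$. Gowers's argument (\cite[Proposition~6.1]{Gow01}; see also~\cite{GT08}) shows that in any subset of $A$ of density $\alpha$ within a line, $\phi$ respects at least $(\alpha\delta)^{O(1)}|G|^3$ additive quadruples. Applying Theorem~\ref{thm:PFR} on lines, one direction at a time, we make $\phi$ a Freiman multihomomorphism on a subset of density $\delta^{O(1)}$. Theorem~\ref{thm:multi} now gives a multiaffine $\Phi$ with $\Exp_h|\widehat{\D^*_hg}(\Phi(h))|^2\ge\delta^{O(1)}$. Expanding the square, we find a multiaffine $\Psi\colon G^m\to\F_p$ and a point $x$ such that
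\begin{equation}\label{eq:Psi}
\Big|\Exp_{h\in G^m}\D^*_hg(x)\,e(-\Psi(h))\Big|\ge\delta^{O(1)}.
\end{equation}

Let $T$ be the $m$-linear part of $\Psi$. We claim that $T$ is nearly symmetric. Fix all coordinates of $h$ except two, called $u$ and $v$. The average over these two has absolute value
\[\eta=\big|\Exp_{u,v}b_1(u)b_2(v)b_3(u+v)e(-\beta(u,v))\big|,\]
where $|b_i|\le1$ and $\beta$ is the part of $\Psi$ bilinear in $(u,v)$. Apply Cauchy--Schwarz to eliminate $b_1$, duplicating $v$ to $v,v'$, and substitute $u=w-v-v'$. For some $w$, the phase of $\beta(v,v')-\beta(v',v)$ then has correlation at least $\eta^2$ with a product of $1$-bounded functions of $v$ and of $v'$. So this bilinear form has bias at least $\eta^8$. Now average over the fixed coordinates, and pass to the $m$-linear part by Cauchy--Schwarz. We get $\bias(T-T^\sigma)\ge\delta^{O(1)}$ for every transposition $\sigma$ of the variables. Since $m<p$, we can define $S=\frac1{m!}\sum_\sigma T^\sigma$, summing over all permutations. By Theorem~\ref{thm:CY}, $\PR(T-S)=O(\log(1/\delta))$.

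Partition $G^m$ according to the values of all factors in a shortest decomposition of $T-S$. There are $\delta^{-O(1)}$ cells, and $T-S$ is constant on each. The indicator of a cell is a product of functions that each omit some $h_j$. Put $P(x)=S(x,\ldots,x)/m!$. Both $\Psi(h)-T(h)$ and $P(x+h_1+\cdots+h_m)-S(h)$ are sums of terms that each omit some $h_j$. Restricting~(\ref{eq:Psi}) to the best cell, we see that $g'=g\cdot e(-P)$ satisfies
\[\Big|\Exp_hg'(x+h_1+\cdots+h_m)\prod_{j=1}^mb_j(h)\Big|\ge\delta^{O(1)},\]
with $|b_j|\le1$ and $b_j$ independent of $h_j$. By $m$ applications of Cauchy--Schwarz, $\norm{g'}_{U^{d-1}}\ge\delta^{O(1)}$. The induction hypothesis and $\deg(P)<d$ give $\norm{g}_{u^d}\ge\delta^{O(1)}$.

This proves the theorem whenever $\norm{g}_{U^d}$ is bounded away from $1$. For the remaining range, put $\alpha=\norm{g}_{u^d}$. By Eisner and Tao~\cite[Theorem~1.1]{ET12}, $\alpha\to1$ as $\norm{g}_{U^d}\to1$, uniformly in $n$.\footnote{Their polynomials take values in $\mathbb{R}/\mathbb{Z}$. In degree below $p$, these are classical up to an additive constant.} Multiplying $g$ by a polynomial phase and a unit scalar, we may write $g=\alpha+u$ with $\Exp u=0$ and $\norm{u}_2^2\le1-\alpha^2$. Expand $\norm{g}_{U^d}^{2^d}$. The vertices of a random cube are pairwise independent, so the terms with one or two copies of $u$ vanish, and those with more are $O(\norm{u}_2^3)$. For $\alpha$ close enough to $1$ we conclude that
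\[\norm{g}_{U^d}^{2^d}\le\alpha^{2^d}+O\big((1-\alpha)^{3/2}\big)\le\alpha.\qedhere\]
\end{proof}

\end{document}
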